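\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Smooth rigidity for volume preserving Anosov flows]{Smooth rigidity for higher dimensional volume preserving Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $C^0$ conjugacies between pinched volume preserving Anosov flows which need not be contact. For flows of dimension at least $5$ which are orbit equivalent to geodesic flows in negative curvature, the answer is complete: such a flow is determined up to smooth conjugacy by its periods if and only if neither of its strong distributions is smooth. In particular, in contrast with dimension $3$, hyperbolic geodesic flows are not rigid among volume preserving flows. We also show that, for strictly $4/9$-pinched metrics in every dimension, a positively weighted marked length spectrum determines the marked length spectrum up to scale.
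\end{abstract}
\maketitle

\section{Introduction}

Let $\phi^t$ be a $C^\infty$ Anosov flow on a closed connected manifold $M$, with generator $X$ and splitting $TM=E^s\oplus\R X\oplus E^u$. We write $E^{0s}$, $E^{0u}$ for the weak distributions and $W^s,W^u,W^{0s},W^{0u}$ for the invariant foliations. A {\it conjugacy} is a homeomorphism $h$ with $h\circ\phi_1^t=\phi_2^t\circ h$ for all $t$. An orbit equivalence of transitive flows can be corrected to a conjugacy exactly when it matches the periods of closed orbits~\cite[Theorem 19.2.9]{KH}. So to ask whether conjugacies are smooth is to ask whether periods determine the flow.

Feldman and Ornstein~\cite{FO} gave a positive answer for $3$-dimensional contact flows. Hamenst\"adt~\cite{Ham} and Gogolev and Rodriguez Hertz~\cite{GRH1,GRH4} extended it to bunched contact flows of any dimension. In dimension $3$ the contact form is not needed: a conjugacy of volume preserving flows is smooth unless they are constant roof suspensions~\cite{GRH2}. Dissipative $3$-dimensional flows are treated in~\cite{GLRH}, and codimension one flows in~\cite{GRH3}. In this paper we remove the contact assumption when both $E^s$ and $E^u$ have dimension at least two. The difficulty is that the strong foliations are then only H\"older, even under strong pinching, so the temporal distance no longer provides $C^1$ matching functions.

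We call $\phi^t$ {\it pinched} if there are a continuous function $\rho>0$ and constants $\kappa<3/2$ and $C$ such that, for all $p\in M$ and $t\ge0$, the singular values of $D\phi^t|_{E^u(p)}$ and of $(D\phi^t|_{E^s(p)})^{-1}$ lie in
$$
[C^{-1}e^{R},\,Ce^{\kappa R}],\qquad R=\int_0^t\rho(\phi^\sigma p)\,d\sigma .
$$
This condition is $C^1$ open and is invariant under smooth time changes. It holds for geodesic flows of strictly $4/9$-pinched metrics.

A pinched flow has $C^1$ weak distributions~\cite{Has}, and its strong leaves carry invariant affine structures~\cite{Sad}. Along a stable leaf we transport $E^s$ by the affine structure, and $E^u\cong TM/E^{0s}$ by the derivative of the weak stable holonomy. Transport along unstable leaves is defined symmetrically, and along orbits we use $D\phi^t$. Loops at $p$ made of such segments define the {\it holonomy group}. The flow is {\it strongly irreducible} if this group preserves no finite union of proper non-zero subspaces of $E^u(p)$ or of $E^s(p)$.

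\begin{theorem}\label{thm_main}
Let $\phi_1^t$ and $\phi_2^t$ be pinched, strongly irreducible, volume preserving Anosov flows with $\dim E_i^s,\dim E_i^u\ge2$, which are conjugate via $h$. Then at least one of the following holds:
\begin{enumerate}
\item $h$ is a $C^\infty$ diffeomorphism;
\item each of the two flows has a $C^\infty$ strong stable or strong unstable distribution;
\item both flows admit global cross-sections, and either their strong foliations are jointly integrable or all four weak distributions are $C^\infty$.
\end{enumerate}
\end{theorem}

The second alternative does not appear in dimension $3$, but here it cannot be removed.

\begin{theorem}\label{thm_flex}
Let $\phi^t$ be a volume preserving Anosov flow such that $E^u$ is $C^\infty$ and $\dim E^u\ge2$. Then $\phi^t$ is a $C^\infty$ limit of volume preserving Anosov flows which are conjugate, but not $C^1$ conjugate, to $\phi^t$.
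\end{theorem}

Say that a flow is {\it of geodesic type} if it is orbit equivalent to the geodesic flow of a closed negatively curved manifold of dimension at least $3$. For such flows irreducibility is automatic and the third alternative is impossible.

\begin{corollary}\label{cor_geo}
Let $\phi^t$ be a pinched volume preserving Anosov flow of geodesic type. The following are equivalent:
\begin{enumerate}
\item every conjugacy from $\phi^t$ to a pinched volume preserving Anosov flow is a $C^\infty$ diffeomorphism;
\item neither $E^s$ nor $E^u$ is $C^\infty$.
\end{enumerate}
\end{corollary}

This covers all volume preserving flows which are $C^1$ close to the geodesic flow of a strictly $4/9$-pinched metric of dimension at least $3$, such as weak magnetic flows, together with all of their smooth time changes.

The weighted marked length spectrum problem of Khalil and Lafont was solved for surfaces in~\cite{GRH2}, where the higher dimensional case is raised as a question.

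\begin{corollary}\label{cor_weight}
Let $g_1$ and $g_2$ be strictly $4/9$-pinched negatively curved metrics on a closed manifold of dimension at least $3$, and let $r_1$, $r_2$ be positive smooth functions on their unit tangent bundles. Assume that $\int_{\gamma_1}r_1=\int_{\gamma_2}r_2$ whenever $\gamma_1$ and $\gamma_2$ are freely homotopic closed geodesics of $g_1$ and $g_2$. Then the geodesic flows are $C^\infty$ orbit equivalent and the marked length spectra are proportional. If $g_1$ is hyperbolic, then $g_2$ is homothetic to $g_1$.
\end{corollary}

\begin{remark}
We do not know how to remove the pinching assumption. Volume preservation is used only through transitivity, except in Sections~\ref{sec_segre} and~\ref{sec_weak}. Corollary~\ref{cor_weight} reduces the weighted problem to the unweighted one; it does not settle the latter.
\end{remark}

\subsection{Organization}
In Section~2 we lift the flow to the cotangent bundle, where it becomes a hyperbolic set of a contact flow. This point of view comes from microlocal analysis~\cite{FT}. The lifted coordinates that we use are versions of the templates of Tsujii and Zhang~\cite{TZ}, which were applied to rigidity in~\cite{GLRH}. The parallel transport is modelled on Kanai's~\cite{Kan}.

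In Section~3 we prove Theorem~\ref{thm_main}. The conjugacy always linearly matches the lifted coordinates, but it might exchange the stable and unstable derivative cocycles, as happens for Ghys' quasi-Fuchsian flows~\cite{Gh} (compare~\cite{GLRH}). The main work is to rule this out. Section~4 contains the proofs of Theorem~\ref{thm_flex} and the corollaries.

\section{Preliminaries}

In this section $\phi^t$ is transitive and pinched. Each statement has a counterpart with stable and unstable exchanged, which we use freely. A family of maps is {\it uniformly smooth} if each derivative is bounded uniformly over the family. By Journ\'e's Lemma~\cite{J}, a map which is uniformly smooth along $W^s$, $W^u$ and the orbits is $C^\infty$.

Fix a small $r>0$. For $t\ge0$ put
$$
B^u_t(p)=\phi^{-T}W^u_r(\phi^Tp),\qquad\text{where }\int_0^T\rho(\phi^\sigma p)\,d\sigma=t,
$$
and define $B^s_t(p)$ symmetrically. These sets have diameter $O(e^{-t})$.

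\subsection{The cotangent lift}
Let $\alpha$ be the continuous $1$-form with $\alpha(X)=1$ and kernel $E^s\oplus E^u$. The Liouville form $\lambda$ is a contact form on $\hat M=\{\omega\in T^*M:\omega(X)=1\}$. It is preserved by the lifted flow $\hat\phi^t$, and so is the graph of $\alpha$. Put
$$
\hat W^u(p)=\{\omega\in\hat M|_{W^u(p)}:\ \omega|_{E^u}=0\}.
$$
This Legendrian submanifold contains $\alpha(W^u(p))$. It is an affine bundle over $W^u(p)$, modelled on the annihilator $V^u\cong(E^s)^*$ of $E^{0u}$. Its tangent space at $\alpha(p)$ fits into an invariant exact sequence
$$
0\to V^u\to\hat E^u\to E^u\to0 .
$$
The form $d\lambda$ gives a perfect pairing $\la\cdot,\cdot\ra$ of $\hat E^u$ with $\hat E^s$, under which $V^u$ is the annihilator of $V^s$. After decreasing $\rho$ and increasing $\kappa$ slightly, the pinching inequalities also hold on $\hat E^u$ and $\hat E^s$. We fix $c$ with
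$$
\kappa<c<2,\qquad c+1>2\kappa .
$$

Choose a continuous, uniformly smooth family of local charts $\ell_p\colon\hat W^u(p)\to\hat E^u(p)$ which are tangent to the identity, respect the fibrations and are affine on the fibers. Since $\kappa<2$, the limit
$$
L_p=\lim_{t\to\infty}D\hat\phi^t\circ\ell_{\phi^{-t}p}\circ\hat\phi^{-t}
$$
exists in $C^\infty_{loc}$. This is the non-stationary linearization~\cite{Sad,Kal}. It is a diffeomorphism, depends continuously on $p$, conjugates $\hat\phi^t$ to $D\hat\phi^t$, is affine on the fibers and covers the linearization of $W^u(p)$. The maps $L_x\circ L_p^{-1}$, $x\in W^u(p)$, are affine. For $x\in W^u(p)$ we write
$$
\hat x=L_p(\alpha(x))\in\hat E^u(p),\qquad \bar x=\text{the projection of $\hat x$ to }E^u(p).
$$
Thus $\bar x$ is a smooth coordinate on $W^u(p)$, while $\hat x$ is in general only H\"older.

Along $W^u$ we transport $\hat E^u$ by the affine structure and $\hat E^s$ by duality. This induces uniformly smooth flow invariant connections on $E^u$ and $TM/E^{0u}$. The difference of two continuous invariant connections along $W^u$ is a bounded invariant tensor, and it vanishes because $\kappa<2$. So these are the transports of the introduction. For the same reason, a smooth invariant volume and a smooth invariant form on $E^u\times TM/E^{0u}$ are parallel along $W^u$.

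\subsection{Charts and the temporal distance}
\begin{lemma}\label{lem_chart}
There is a uniformly smooth family of charts $(u,v,\tau)\in E^u(p)\times E^s(p)\times\R$ centered at $p$, with $X=\partial_\tau$, having the following property. Write points of $\hat M$ as $d\tau+\nu\,du+\mu\,dv$ and put $\xi=(u,\mu)$, $\eta=(v,\nu)$. Then $\hat W^u(p)$ and $\hat W^s(p)$ are the $\xi$-axis and the $\eta$-axis, and $\xi$, $\eta$ restrict to the linearizing coordinates on them.
\end{lemma}

\begin{proof}
Start with a chart in which $W^u(p)$ and $W^s(p)$ are the linearized axes. Then $L_p(u,\mu)=(u,A(u)\mu+b(u))$ with $A(0)=I$ and $b=O(|u|^2)$. The substitution $v=A(u)^Tv'$, $\tau=\tau'+b(u)\cdot v'$ turns $L_p$ into the identity, and it does not change the coordinates on $\hat W^s(p)$. Now make the symmetric substitution.
\end{proof}

In such a chart $\la\xi,\eta\ra=\mu\cdot v-\nu\cdot u$ and $\lambda=d\hat\tau-\la d\xi,\eta\ra$, where $\hat\tau=\tau+\mu\cdot v$. For $x\in W^u_r(p)$ and $y\in W^s_r(p)$, the Legendrian leaves have uniformly smooth generating functions:
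\begin{align*}
\hat W^u(y)&=\{\eta=dU_y(\xi),\ \hat\tau=U_y(\xi)\},& U_y(0)&=0,& dU_y(0)&=\hat y,\\
\hat W^s(x)&=\{\xi=dS_x(\eta),\ \hat\tau=\la\xi,\eta\ra-S_x(\eta)\},& S_x(0)&=0,& dS_x(0)&=\hat x.
\end{align*}
We write $U_y''$ and $S_x''$ for their Hessians at $0$. Let $s(x)\colon E^s(p)\to E^u(p)$ be the {\it slope} of $E^{0s}(x)$, so that $E^{0s}(x)=\{u=s(x)v\}$. Let $s'(y)$ be the slope of $E^{0u}(y)$. Since $V^s$ is the annihilator of $E^{0s}$,
\begin{equation}\label{eq_slope}
S''_x\big((0,\nu),(v,\nu')\big)=-\nu\cdot s(x)v .
\end{equation}
The coordinate frames are parallel along the axes. Hence slopes computed in charts at two points of one leaf differ, after transport, by a uniformly smooth function on that leaf.

The time one map induces a symplectic map $(\xi,\eta)\mapsto(\xi',\eta')$ which preserves both axes and is linear on them. Therefore
\begin{equation}\label{eq_map}
\xi'=A\xi+O(|\xi|^2|\eta|),\qquad\eta'=A^{-*}\eta+O(|\xi||\eta|^2).
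\end{equation}
Differentiating along the $\xi$-axis gives
\begin{equation}\label{eq_cocycle}
S''_{\phi^1x}=A\,S''_x\,A^*+R_p(\hat x),
\end{equation}
where $R_p$ is a uniformly smooth function of $\xi$ and $R_p=O(|\xi|^2)$. The block of $R_p$ which occurs in~\eqref{eq_slope} depends only on $u$, because it describes the action of $D\phi^1$ on planes.

\begin{lemma}\label{lem_est}
If $y\in B_t^s(p)$, then $|dU_y(\xi)-\hat y|\le Ce^{-ct}|\xi|$.
\end{lemma}

\begin{proof}
Let $(\xi_j,\eta_j)$, $0\le j\le n$, be the orbit segment which ends at $(\xi,dU_y(\xi))$ and starts on $\hat W^u(y_0)$, where $y_0=\phi^{-n}y\in W_r^s(\phi^{-n}p)$. Let $t_j$ be the integral of $\rho$ up to step $j$; we may assume that $t_n=t$. Then $|\xi_j|\le Ce^{t_j-t}|\xi|$, so $\sum|\xi_j|$ is bounded, and~\eqref{eq_map} gives $|\eta_j|\le Ce^{-t_j}$. Also $\eta_0=\hat y_0+O(|\xi_0|)$. Summing the errors in~\eqref{eq_map}, we get
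$$
|\eta_n-\hat y|\le Ce^{-t}|\xi_0|+C\sum_je^{t_j-t}|\xi_j|e^{-2t_j}\le C(1+t)e^{-2t}|\xi| .\qedhere
$$
\end{proof}

Let $z=W^s_{loc}(x)\cap W^{0u}_{loc}(y)$. The {\it temporal distance} $\Delta(x,y)$ is the small time for which $\phi^{\Delta}z\in W^u_{loc}(y)$. It is preserved by conjugacies. If $\alpha(z)$ has coordinates $(\xi,\eta)$, then $\xi=dS_x(\eta)$, $\eta=dU_y(\xi)$ and
$$
\Delta(x,y)=U_y(\xi)+S_x(\eta)-\la\xi,\eta\ra .
$$
For $x\in B^u_t(p)$ and $y\in W^s_r(p)$, Lemma~\ref{lem_est} applied to $S_x$ and Taylor's formula for $U_y$ give
\begin{gather}
\xi=\hat x+O(e^{-ct}),\qquad\eta=\hat y+U_y''\hat x+O(e^{-ct}),\label{eq_point}\\
\Delta(x,y)=S_x(\hat y)+\tfrac12U''_y(\hat x,\hat x)+O(e^{-(c+1)t})=\la\hat x,\hat y\ra+O(e^{-ct}).\label{eq_delta}
\end{gather}

\subsection{The span of the lifted leaves}
Let $T^u(p)\subset\hat E^u(p)$ be the span of all $\hat x$, $x\in W^u(p)$. It projects onto $E^u(p)$.

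\begin{lemma}\label{lem_span}
The spaces $T^u(p)$ form a continuous subbundle which is invariant under all transports. For each $t$, every unit vector of $T^u(p)$ can be written as $\sum c_j\hat x_j$ with $x_j\in B^u_t(p)$ and $\sum|c_j|\le Ce^{\kappa t}$. In particular, a linear map which is $O(e^{-ct})$ on $\{\hat x:x\in B_t^u(p)\}$ vanishes on $T^u(p)$.
\end{lemma}

\begin{proof}
The dimension of $T^u$ is lower semicontinuous. It is constant on weak unstable leaves, and these are dense, so it is constant. By compactness, pieces of leaves of a fixed size span $T^u$ uniformly. Applying the flow gives the bound on the coefficients.

It remains to check invariance along $W^s$. For $y\in W^s_r(p)$, the transport $H\colon\hat E^u(p)\to\hat E^u(y)$ is the inverse of $d\xi$. If $x\in B^u_t(p)$, then~\eqref{eq_point} shows that the point of $W^u(y)$ on the orbit of $z$ has lifted coordinate $H\hat x+O(e^{-ct})$. So $H\hat x$ is $O(e^{-ct})$ modulo $T^u(y)$, and hence $HT^u(p)\subset T^u(y)$.
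\end{proof}

\begin{lemma}\label{lem_dense}
Assume that $T^u=\hat E^u$.
\begin{enumerate}
\item If a smooth function on $\hat E^u(p)$ vanishes at $\hat x$ for all $x$ in an open subset of $W^u(p)$, then it vanishes to infinite order at these points.
\item For each $k\ge3$ and $\sigma\ge0$ there are $x_j\in B^u_\sigma(p)$ and tensors $c_j$, with $\sum|c_j|\le C_ke^{2\kappa\sigma}$, such that for all smooth $F$
$$
F''(0)=\sum c_jF(\hat x_j)+O_k\big(e^{(2\kappa-k)\sigma}\|F\|_{C^k}\big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the differential of the function at $\hat x$ is $O(e^{-2t})$ on the vectors $\hat z-\hat x$, $z\in B^u_t(x)$. So it vanishes by Lemma~\ref{lem_span}, and we can repeat the argument for the derivatives. By (1), a polynomial is determined by its values at the points $\hat x$, $x\in W^u_r(p)$. By compactness, for $\sigma=0$ there are formulas as in (2) which are exact on polynomials of degree less than $k$ and have bounded coefficients. Apply the linear dynamics to these formulas and use Taylor's theorem.
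\end{proof}

The next lemma turns approximation by smooth functions into smoothness. We denote by $u_z$ the $u$-coordinate of $z$.

\begin{lemma}\label{lem_smooth}
Let $f(x)$, $x\in W^u_r(p)$, be a bounded family of linear maps defined on $T^s(p)$. Assume that there are uniformly smooth functions $D_y$ such that
$$
f(x)\hat y=D_y(u_z)+O(e^{-ct})
$$
for all large $t$, all $y\in B^s_t(p)$ and all $x$. Then $f$ is a smooth function of $\bar x$ near $p$, with uniform bounds.
\end{lemma}

\begin{proof}
The continuous map $\bar x\mapsto u_z=\bar x+O(e^{-t})$ covers a fixed ball, and $D_y=O(e^{-t})$ on this ball. By interpolation with high derivatives, $dD_y=O(e^{-(c-1)t})$. So we may replace $u_z$ by $\bar x$. By Lemma~\ref{lem_span}, $f$ is then within $O(e^{(\kappa-c)t})$ of a function $f_t$ with $\|f_t\|_{C^k}\le C_ke^{\kappa t}$ for every $k$. Interpolating once more, $\sum_n(f_{n+1}-f_n)$ converges in every $C^k$.
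\end{proof}

\begin{proposition}\label{prop_types}
A strongly irreducible flow is of one of the following types.
\begin{enumerate}
\item {\it Flat:} $\alpha$ is smooth and closed.
\item {\it Contact:} $\alpha$ is a smooth contact form, $T^u\cong E^u$ and $T^s\cong E^s$.
\item {\it Full:} $T^u=\hat E^u$ and $T^s=\hat E^s$.
\item {\it Mixed:} up to time reversal, $T^u=\hat E^u$, $T^s\cong E^s$ and $E^u$ is $C^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
The subspace $T^u\cap V^u$ of $V^u\cong(E^s)^*$ is holonomy invariant. So either $T^u=\hat E^u$, or $T^u$ projects isomorphically to $E^u$. In the latter case $\alpha(W^u(p))=L_p^{-1}T^u(p)$, and $\alpha$ is uniformly smooth along $W^u$. If this happens for both $T^u$ and $T^s$, then $\alpha$ is smooth and $d\alpha$ is the restriction of the pairing to $T^u\times T^s$. The kernels of this restriction are invariant, so the flow is flat or contact.

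Assume that $T^u=\hat E^u$ and $T^s\cong E^s$. In the chart at $p$, the form $\alpha$ has $\nu$-coordinate $P_x(v)$ along $W^s(x)$, where the functions $P_x$ are uniformly smooth and $P_p$ is linear. Put $\Pi(v,\nu)=\nu-P_pv$. Then $\Pi\hat y=0$, so~\eqref{eq_point} gives
$$
\Pi\,U_y''\hat x=(P_x-P_p)(v_z)+O(e^{-ct}),\qquad x\in B^u_t(p).
$$
By Lemma~\ref{lem_smooth}, $\Pi U''_y$ is uniformly smooth in $\bar y$. On $V^u$ this map equals $-s'(y)^T$. Thus $E^{0u}$, and therefore $E^u=E^{0u}\cap\ker\alpha$, is uniformly smooth along $W^s$. Now apply Journ\'e's Lemma.
\end{proof}

\section{Proof of Theorem~\ref{thm_main}}

We identify the two manifolds topologically via $h$, and we mark objects of $\phi_i^t$ with the index $i$. Assume that alternative (2) fails; say $\phi_1^t$ has no smooth strong distribution.

If one of the flows is flat, then $\Delta\equiv0$, so the strong foliations of both flows are jointly integrable. A closed form which is positive on $X$ yields a global cross-section, and the existence of a cross-section is a topological property~\cite{Sch}. This is alternative (3).

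So we assume that $\phi_1^t$ is contact or full, and that $\phi_2^t$ is contact, full or mixed. In the last case we reverse time, if necessary, so that $E^u_2$ is smooth. In all cases $T_i^u$ annihilates no non-zero vector of $T^s_i$.

\subsection{Matching the lifted coordinates}
\begin{lemma}\label{lem_match}
For all $p$, $x\in W^u(p)$ and $y\in W^s(p)$ we have $\la\hat x_1,\hat y_1\ra=\la\hat x_2,\hat y_2\ra$.
\end{lemma}

\begin{proof}
By continuity we may assume that $p$ is periodic. Let $a_i$ be the smallest contraction exponent on $T^s_i(p)$. All exponents on this space are less than $\frac32a_i$. We claim that for $x\in W^u_r(p)$, $y\in\phi^TW^s_r(\phi^{-T}p)$ and every $\eps>0$,
\begin{equation}\label{eq_per}
\Delta(x,y)=\la\hat x_i,\hat y_i\ra+O(e^{-(2a_i-\eps)T}).
\end{equation}
In the contact and full cases $a_i$ is also the smallest exponent on $\hat E_i^s(p)$. The proof of Lemma~\ref{lem_est} uses pinching only along the orbit of $p$, so we may run it with a constant $\rho$ close to $a_i$. This gives~\eqref{eq_per}. In the mixed case $U_y$ depends smoothly on $\bar y$. By Lemmas~\ref{lem_est} and~\ref{lem_span}, its part which is linear in $\bar y$ equals $\la\cdot,\hat y\ra$. So the error is $O(|\bar y|^2)$, which again gives~\eqref{eq_per}.

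By~\eqref{eq_per} and non-degeneracy, the supremum of $|\Delta(x,y)|$ over these $x$ and $y$ is $e^{-a_iT+o(T)}$. Hence $a_1=a_2=:a$. The pairs $(\hat y_1,\hat y_2)$ span a subspace of $T_1^s(p)\oplus T^s_2(p)$ which is invariant under the return map and has exponents less than $\frac32a$. As in Lemma~\ref{lem_span}, \eqref{eq_per} forces the linear functional $\la\hat x_1,\cdot\ra-\la\hat x_2,\cdot\ra$ to vanish on this subspace. Flow invariance extends the identity to all $x$.
\end{proof}

The span of the functions $x\mapsto\la\hat x_i,\hat y_i\ra$, $y\in W^s(p)$, is thus identified with both $T_1^s(p)$ and $T_2^s(p)$. So $\hat y_2=\Lambda^s_p\hat y_1$ for a continuous family of linear isomorphisms $\Lambda^s_p$.

Assume that $\phi_1^t$ is contact. Then $\dim T_2^s=\dim E^s$, and $\bar y_2$ is an invertible linear function of $\bar y_1$. So $h$ and $h^{-1}$ are uniformly smooth along stable leaves. If $\phi^t_2$ were mixed, the holonomies of $W_1^u$ between weak stable leaves would be uniformly smooth, like those of $W^u_2$. Then $E_1^u$ would be smooth by Journ\'e's Lemma, which we have excluded. So $\phi^t_2$ is contact. The same argument then applies along unstable leaves, and $h$ is a $C^\infty$ diffeomorphism.

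Assume now that $\phi_1^t$ is full. Then so is $\phi_2^t$. We use $\Lambda^s$ and the analogous $\Lambda^u$ to identify the lifted bundles of the two flows. This respects the lifted coordinates, the dynamics, the pairing and all transports. In particular, we can use the same $\rho$ and $\kappa$ for both flows.

The subspace $V_1^u\cap V_2^u$ is holonomy invariant, and so is $V_1^s\cap V^s_2$. If one of them is non-zero, then $V_1^u=V_2^u$ and $V_1^s=V_2^s$. In this case $h$ is linear in the coordinates $\bar x$ and $\bar y$, and it is a $C^\infty$ diffeomorphism by Journ\'e's Lemma.

In the remaining case all four strong distributions have the same dimension $d\ge2$, and
\begin{equation}\label{eq_swap}
\hat E^u=E_1^u\oplus E_2^u,\quad \hat E^s=E_1^s\oplus E^s_2,\quad E_2^u=V_1^u=(E_1^s)^*,\quad E_2^s=V_1^s=(E_1^u)^* .
\end{equation}
We write $\hat x=(x_1,x_2)$ and $\hat y=(y_1,y_2)$, where $x_i$ and $y_i$ are the linear coordinates of the flow $\phi_i^t$. By Lemma~\ref{lem_dense}(1),
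\begin{equation}\label{eq_indep}
\text{no non-zero linear function of $x_2$ is a smooth function of $x_1$.}
\end{equation}
We will show that~\eqref{eq_swap} implies alternative (3).

\subsection{The second order relation}
Consider a tensor $P\in(E_1^u\otimes E_2^u\otimes E_1^s\otimes E_2^s)^*$. For $w\in E_1^u$ and $\theta\in E^u_2$ we view $P(w,\theta)$ as a map $E_1^s\to E_1^u$. Symmetrically, for $w\in E_1^s$ and $\theta\in E_2^s$ we view $P(w,\theta)$ as a map $E_1^u\to E_1^s$.

\begin{lemma}\label{lem_P}
There is such a tensor field $P$, invariant under all transports, for which
$$
ds_1(x)=P(\cdot,x_2)+dG(x_1),\qquad ds_1'(y)=\pm P(\cdot,y_2)+dG'(y_1)
$$
on local unstable and stable leaves, respectively. Here $G$ and $G'$ are uniformly smooth. The same holds for $\phi_2^t$, with the same tensor up to sign.
\end{lemma}

\begin{proof}
Put $F^u(x)=S''_{1,x}-S''_{2,x}$ and $F^s(y)=U''_{1,y}-U''_{2,y}$.

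{\it Step 1: $F^u$ is almost quadratic at small scales.} For $x\in B^u_t(p)$, subtracting the two versions of~\eqref{eq_delta} gives
$$
(S_{1,x}-S_{2,x})(\hat y)=-\tfrac12F^s(y)(\hat x,\hat x)+O(e^{-(c+1)t}).
$$
Apply Lemma~\ref{lem_dense}(2) on the stable leaf to $S_{1,x}-S_{2,x}$, with $\sigma=\eps t$, where $\eps$ is small and then $k$ is large. For some $c'$ with $2\kappa<c'<3$ we obtain
\begin{equation}\label{eq_Qt}
F^u(x)=Q_t(\hat x,\hat x)+O(e^{-c't}),\qquad Q_t=-\tfrac12\sum_jc_j\otimes F^s(y_j).
\end{equation}

{\it Step 2: $F^u$ is a smooth function of $\hat x$.} The function $F^u$ satisfies~\eqref{eq_cocycle} with $R=R_1-R_2$. Let $x\in W^u_r(p)$. Iterate~\eqref{eq_cocycle}, starting from a point $\phi^{-n}x\in B^u_t(\phi^{-n}p)$, and use~\eqref{eq_Qt} there. The dynamics expands the values of $F^u$ by at most $Ce^{2\kappa t}$, so the error from~\eqref{eq_Qt} tends to zero. The terms $R$ contribute quadratic forms in $\hat x$ and cubic remainders. Since $2\kappa<3$, the series of remainders converges in $C^\infty$ to a function $C^u=O(|\xi|^3)$. Thus $F^u(x)-C^u(\hat x)$ is a uniform limit of quadratic forms, and
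$$
F^u(x)=Q^u(\hat x,\hat x)+C^u(\hat x).
$$
By Lemma~\ref{lem_dense}, $Q^u$ is uniformly bounded. Likewise $F^s(y)=Q^s(\hat y,\hat y)+C^s(\hat y)$.

Now $Q_t-Q^u$ is $O(e^{-c't})$ on $B^u_t(p)$, so $Q_t\to Q^u$ by Lemma~\ref{lem_dense}(2). The same lemma, applied to the formula for $Q_t$, gives $Q_t\to-Q^s$. Hence $Q^u=-Q^s$ as elements of $S^2(\hat E^u)^*\otimes S^2(\hat E^s)^*$.

{\it Step 3: the slopes.} Restrict $F^u(x)$ to $V_1^s\times V_2^s$. By~\eqref{eq_slope}, the restriction of $S''_{i,x}$ is the slope $s_i(x)$, up to sign and transposition. The corresponding block of $R_i$ depends only on $x_i$, so that of $C^u$ is a function of $x_1$ plus a function of $x_2$. Therefore
\begin{equation}\label{eq_ss}
s_1(x)\pm s_2(x)^T=P(x_1,x_2)+G(x_1)+G_2(x_2),
\end{equation}
where $P$ is a fixed multiple of the mixed block of $Q^u$, and $G$, $G_2$ are uniformly smooth.

Apply Lemma~\ref{lem_est} in the chart at $x$. It shows that on $B^u_t(x)$ the slope $s_i$ agrees with an affine function of $x_i$ up to $O(e^{-ct})$. By Lemma~\ref{lem_span}, we may equate the linear parts of the two sides of~\eqref{eq_ss} on all of $E_1^u\oplus E_2^u$. The two components give the formulas for $ds_1$ and $ds_2$.

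By~\eqref{eq_indep}, the formula for $ds_1$ characterizes $P$. Moving the base point along $W^u$ or along the flow changes $x_2$ by an affine map and $s_1$ by a smooth function. So $P$ is parallel along $W^u$ and flow invariant. Since $Q^s=-Q^u$, the same argument on stable leaves produces the same tensor up to sign. Hence $P$ is also parallel along $W^s$.
\end{proof}

\subsection{The tensor $P$ is zero or decomposable}
Let $\mathfrak g$ be the Lie algebra of the Zariski closure of the holonomy group of $\phi_1^t$. Let $\mathcal G$ be the Zariski closure of the action of this group on $E_1^u(p)$, and let $\mathfrak g^u$ be its Lie algebra. By strong irreducibility, $\mathfrak g$ is irreducible on $E_1^u(p)$ and on $E_1^s(p)$, and hence reductive.

\begin{lemma}\label{lem_curv}
For all $\theta\in E_2^u$ and $w\in E_1^s$, the endomorphism $e\mapsto P(e,\theta)w$ of $E_1^u$ belongs to $\mathfrak g^u$.
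\end{lemma}

\begin{proof}
We work in the chart of $\phi^t_1$. Let $x\in W^u_r(p)$ and $y\in B^s_t(p)$, and consider the loop $p\to x\to z\to y\to p$. Transport along the two axes is trivial. Transport along $W^s(x)$ is given by a uniformly smooth connection whose coefficient at $x$ is $ds_1(x)$, and $v_z=y_1+O(e^{-ct})$. Transport along $W^u(y)$ is a uniformly smooth function $\Psi_y$ of $u_z$, and $\Psi_y\to I$ as $t\to\infty$. The slope of $E^{0u}_1$ at $z$ is $O(e^{-ct})$ by Lemma~\ref{lem_est}. Therefore
$$
\Psi_y(u_z)\big(I+ds_1(x)y_1+O(e^{-ct})\big)\in\mathcal G .
$$
Let $\pi$ be a submersion defined near $I$, with $\pi(I)=0$, whose level sets are the local cosets $\mathcal Gg$. Then
$$
d\pi\big(ds_1(x)y_1\big)=\pi\big(\Psi_y(u_z)^{-1}\big)+O(e^{-ct}).
$$
By Lemma~\ref{lem_smooth}, $d\pi(ds_1(x)w)$ is a smooth function of $x_1$. By Lemma~\ref{lem_P} and~\eqref{eq_indep}, $d\pi(P(\cdot,\theta)w)=0$.
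\end{proof}

\begin{lemma}\label{lem_rank}
If $P\ne0$, then $P(e,\theta)=g(e,\theta)J$, where $J\colon E_1^s\to E_1^u$ is an isomorphism and $g$ is a non-degenerate pairing. Viewed as a map $E_1^u\to(E_2^u)^*=E_1^s$, the pairing $g$ is a multiple of $J^{-1}$.
\end{lemma}

\begin{proof}
Regard $x_2$ as a continuous function of $x_1$. By Lemma~\ref{lem_P}, the matrix valued $1$-form $P(\cdot,x_2)$ is exact. So $x_2$ solves the constant coefficient system $d(P(\cdot,x_2))=0$, whose symbol is $\theta\mapsto\zeta\wedge P(\cdot,\theta)$. If this symbol were injective for every real $\zeta\ne0$, then $x_2$ would be smooth by elliptic regularity, contrary to~\eqref{eq_indep}. Hence the invariant cone
$$
\mathcal C=\{\theta\in E_2^u:\ e\mapsto P(e,\theta)\text{ has rank at most one}\}
$$
contains some $\theta\ne0$. By irreducibility $P(\cdot,\theta)\neq0$. So Lemma~\ref{lem_curv} gives an element of rank one in $\mathfrak g^u$.

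Such an element cannot commute with a complex structure, so $\mathfrak g^u$ is absolutely irreducible. An irreducible complex linear Lie algebra which contains an element of rank one is $\mathfrak{sl}$, $\mathfrak{gl}$, $\mathfrak{sp}$ or $\mathfrak{csp}$~\cite{GQS}. Thus $\mathfrak g$ has a simple ideal $\mathfrak s$ which acts on $E_1^u$ as $\mathfrak{sl}(d,\R)$ or $\mathfrak{sp}(d,\R)$.

If $\mathfrak s$ acted trivially on $E^s_1$, then invariance of $P$ would force all the maps $P(\cdot,\theta)w$ to commute with $\mathfrak s$. They would be scalar, whereas one of them has rank one. So $E_1^s$ is a non-trivial $d$-dimensional representation of $\mathfrak s$, that is, the standard one or its dual. The corresponding group is transitive on the lines of $E_2^u=(E_1^s)^*$. Hence $\mathcal C=E_2^u$.

The members of a linear space of maps of rank at most one have either a common kernel or a common image line. A common kernel would be an invariant hyperplane in $E_1^u$. So they have a common image $\R J$, which gives the formula for $P$. The kernels of $J$ and $g$ are invariant, hence zero. Finally, $J\circ g$ commutes with $\mathfrak s$, so it is scalar.
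\end{proof}

\subsection{Volume preservation forces $P=0$}\label{sec_segre}
Assume that $P\ne0$. We work with $\phi_1^t$ and drop the index. The line $\R J$ is invariant under all transports. By Lemmas~\ref{lem_P} and~\ref{lem_rank}, there are real $C^1$ functions $\varphi$ and $\psi$ on local leaves such that
$$
s=\varphi J+G,\qquad s'=\psi J^{-1}+G',\qquad d\varphi=g(\cdot,x_2).
$$

Let $\mathcal A\subset\operatorname{End}(TM/\R X)$ be the bundle of algebras generated by
$$
\begin{pmatrix}0&J\\0&0\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}0&0\\J^{-1}&0\end{pmatrix}
$$
with respect to $E^u\oplus E^s$. Its fibers are isomorphic to the algebra of $2\times2$ matrices. In the chart at $p$, the algebra $\mathcal A(x)$ for $x\in W^u_r(p)$ is the conjugate of $\mathcal A(p)$ by
$$
\begin{pmatrix}1&s\\0&1\end{pmatrix}=\begin{pmatrix}1&G\\0&1\end{pmatrix}\begin{pmatrix}1&\varphi J\\0&1\end{pmatrix}.
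$$
The last factor belongs to $\mathcal A(p)$. So $\mathcal A$ is uniformly smooth along $W^u$, and in the same way along $W^s$. By Journ\'e's Lemma, $\mathcal A$ is a smooth subbundle.

On a transversal through $p$, choose a smooth frame $e_1,\dots,e_d,f_1,\dots,f_d$ in which $\mathcal A$ acts by the same $2\times2$ matrix on each pair $(e_j,f_j)$. We can arrange that $e_j=\partial_{u_j}$ and $f_j=(GJ^{-1}e_j,J^{-1}e_j)$ along $W^u(p)$. The stable distribution is the image of an idempotent of $\mathcal A$. So it is spanned by
$$
Y_j=f_j+\varphi e_j,
$$
where now $\varphi$ is a $C^1$ function on the transversal which extends the previous one. Put $\varphi_j=e_j\varphi$. We compute at points of $W^u(p)$, and write $\equiv$ for equality modulo smooth functions of the point and of the value of $\varphi$.

Along stable leaves, the connection on the normal bundle is the Bott connection:
$$
\nabla_{Y_i}e_j=[Y_i,e_j]\equiv-\varphi_je_i .
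$$
The map $J$ is a multiple of $Y_j\mapsto e_j$, and the line $\R J$ is parallel. So the affine connection of the stable leaf satisfies
$$
\nabla_{Y_i}Y_j\equiv-\varphi_jY_i+\chi_iY_j
$$
for some functions $\chi_i$. This connection is torsion free. The coefficients of $[Y_i,Y_j]$ in the frame $(Y_k)$ can be read off from its $f$-components, so they are $\equiv0$. Therefore
$$
(\chi_i+\varphi_i)Y_j-(\chi_j+\varphi_j)Y_i\equiv0 ,
$$
and, since $d\ge2$, we get $\chi_i\equiv-\varphi_i$.

The invariant transverse volume is parallel. Its value on the frame $(e,Y)$ equals its value on $(e,f)$, which is a smooth function. Differentiating along $Y_i$ and taking the traces of the two connections, we obtain
$$
0\equiv-\varphi_i+(-\varphi_i+d\chi_i)\equiv-(d+2)\varphi_i .
$$
So on $W^u(p)$ the differential of $\varphi$ is a smooth function of $x_1$ and $\varphi$. Hence $\varphi$ is smooth, and so is $g(\cdot,x_2)$. This contradicts~\eqref{eq_indep}. We conclude that $P=0$.

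\subsection{The case of smooth weak foliations}\label{sec_weak}
Since $P=0$, Lemma~\ref{lem_P} and Journ\'e's Lemma show that all four weak distributions are smooth.

Consider the line bundle of densities on $TM/E_i^{0s}$. It has the Bott connection along $W_i^{0s}$. The invariant volume makes it dual to the bundle of densities on $TM/E_i^{0u}$, so it also has a Bott connection along $W_i^{0u}$. The two agree along the flow, and together they define a smooth connection. Its parallel transport is the one induced by the transport of $E_i^u$.

The curvature $\Omega_i$ of this connection is a smooth invariant $2$-form. It vanishes on weak leaves and is parallel along $W_i^u$. Integrate it over the rectangle spanned by $x\in W^u_r(p)$ and $y\in B^s_t(p)$, in smooth product coordinates for the weak foliations. This shows that the logarithm of the holonomy around the rectangle is, up to a fixed sign, $\Omega_i(x_i,y_i)+O(e^{-2t})$.

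By~\eqref{eq_swap} and volume preservation, the density bundles of $E_1^u$ and $E_2^u$ are isomorphic, compatibly with all transports. So the two holonomies coincide. By Lemma~\ref{lem_span},
$$
\Omega_1(x_1,y_1)=\Omega_2(x_2,y_2)\quad\text{on all of }\hat E^u\times\hat E^s .
$$
Taking $x_2=0$, and then $x_1=0$, we get $\Omega_1=\Omega_2=0$.

Thus the connections are flat, and their connection forms with respect to a smooth norm are closed. The value of such a form on $X_i$ is, up to sign, the growth rate of the unstable Jacobian. After averaging the norm in time it is nowhere zero. So both flows have global cross-sections, which is alternative (3). This completes the proof of Theorem~\ref{thm_main}. \qed

\section{Proof of Theorem~\ref{thm_flex} and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm_flex}]
The construction is in the spirit of de la Llave's example~\cite{dlL}. Let $Y$ be a small smooth vector field tangent to $E^u$, and let $\psi^t$ be the flow of $X+Y$. The fields $X$ and $X+Y$ have the same projections to the local leaf spaces of $W^u$. So $\psi^t(W^u(x))=W^u(\phi^tx)$, and $\psi^t$ uniformly expands these leaves. Therefore
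$$
h(x)=\lim_{t\to\infty}\psi^{-t}(\phi^tx)
$$
converges uniformly along the leaves. It is a conjugacy, with inverse $\lim\phi^{-t}\circ\psi^t$.

Near a periodic point $p$, choose coordinates $(u,w,\tau)$ in which $X=\partial_\tau$, the unstable plaques are $\{(w,\tau)=const\}$, and the volume is standard. Let $B$ be a small traceless matrix. Since $\dim E^u\ge2$, there is a compactly supported divergence free field $Y_B(u)$ which equals $Bu$ near $0$ and depends linearly on $B$. Put $Y=\chi(w,\tau)Y_B(u)$, where $\chi$ is a bump function with $\int\chi(0,\tau)\,d\tau=1$.

Then $\psi^t$ preserves volume and has the same periodic orbit through $p$. The return map $A$ on $E^u(p)$ is replaced by $Ae^B$, up to conjugation. The analytic function $B\mapsto\operatorname{tr}(Ae^B)$ is not constant, because the special linear group lies in no affine hyperplane. So it takes uncountably many values in every neighborhood of $0$. The flow $\phi^t$ has only countably many periodic orbits. Hence $\psi^t$ is not $C^1$ conjugate to $\phi^t$ for some arbitrarily small $B$.
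\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_geo}]
Pinching is an open condition, so Theorem~\ref{thm_flex} and its time reversal show that (1) implies (2).

For the converse, a flow of geodesic type has no cross-section, since a closed geodesic and its reverse represent opposite homology classes. By Theorem~\ref{thm_main}, it remains to check that every pinched flow of geodesic type is strongly irreducible. We use the idea of Foulon~\cite{Fou}.

Suppose that the holonomy group preserves a finite union of proper non-zero subspaces of $E^u(p)$. Transporting them, we obtain a continuous proper subbundle $F\neq0$ of $E^u$ on the universal cover which is invariant under all transports. In the affine structure of each unstable leaf, $F$ integrates to a foliation by parallel planes. The weak stable holonomies are $C^1$ and preserve $F$, so they preserve these foliations.

The space of weak stable leaves on the universal cover is a sphere $S^d$, and each unstable leaf projects homeomorphically onto the complement of one point. So we get a $C^0$ foliation of $S^d$. In a chart $S^d\setminus\{\infty\}\cong\R^d$ it consists of parallel planes of positive dimension and codimension. Take a plane which is not contained in the leaf of $\infty$. Its closure is the union of the plane and $\infty$. This set is not saturated, which is impossible for the closure of a leaf. The same argument applies to $E^s$.
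\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_weight}]
Let $X_i$ generate the geodesic flow of $g_i$. The flows of $X_i/r_i$ are pinched, volume preserving and of geodesic type. They have the same periods, so they are conjugate. As in the previous proof, Theorem~\ref{thm_main} leaves two cases.

In the first case each time changed flow has a smooth strong distribution. Then each geodesic flow has a smooth weak distribution, and, by the flip symmetry, a smooth Anosov splitting. By~\cite{BFL,BCG} both metrics are locally symmetric, and by pinching they have constant curvature. Mostow rigidity gives all of the conclusions.

In the second case the conjugacy is a smooth orbit equivalence of the geodesic flows. These flows have $C^1$ Anosov splittings. By~\cite[Theorem 7.1]{GRH5}, there are then a constant $a>0$ and a closed $1$-form $\omega$ such that the lengths of corresponding closed geodesics satisfy $\ell_1(\gamma)=a\ell_2(\gamma)+\int_\gamma\omega$. Comparing $\gamma$ with its reverse gives $\ell_1=a\ell_2$. The last assertion of the corollary follows from marked length spectrum rigidity of hyperbolic metrics~\cite{Ham2}.
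\end{proof}

\end{document}
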